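\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\Xb}{\overline{X}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\title[Perverse sheaves and large fundamental groups]{Perverse sheaves on compact and open K\"ahler manifolds with large fundamental groups}
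\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the conjecture of Arapura and Wang that every complex perverse sheaf on an aspherical compact K\"ahler manifold has non-negative Euler characteristic. The inequality holds more generally on any Zariski open subset of a compact K\"ahler manifold whose fundamental group is large and large at infinity. Neither projectivity nor linearity is assumed. We deduce it from the vanishing of the $L^2$-Betti numbers of perverse sheaves in nonzero degrees. The proof combines a convexity property of Hodge norms with the construction of almost plurisubharmonic functions having a pole along the diagonal.
\end{abstract}

\maketitle

\section{Introduction}

According to the Singer--Hopf conjecture, an aspherical compact K\"ahler manifold $X$ of dimension $n$ should satisfy $(-1)^n\chi(X)\ge 0$. Gromov \cite{Gr} proved this for K\"ahler hyperbolic manifolds, using $L^2$-cohomology. The number $(-1)^n\chi(X)$ is the Euler characteristic of the perverse sheaf $\C_X[n]$. Following work of Liu, Maxim and Wang \cite{LMW} in the projective case, Arapura and Wang proposed a stronger statement.

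\begin{conj}[{\cite[Conjecture 1.2]{AW}}]\label{conj}
Every perverse sheaf $\sP$ of complex vector spaces on an aspherical compact K\"ahler manifold $X$ satisfies $\chi(X,\sP)\ge0$.
\end{conj}

They proved the inequality when the bisectional curvature is non-positive. They also proved it when the algebraic fundamental group is large and there is an almost faithful semisimple representation of one of two kinds: a cohomologically rigid one, with $X$ projective, or a discrete one underlying a variation of Hodge structure \cite[Theorems 1.7 and 1.9]{AW}. Deng and Wang \cite{DW} proved it for all projective manifolds with a large linear representation, and asked for quasi-projective analogues. For open varieties the inequality holds on semiabelian varieties \cite{FK} and, by work of Arapura and Patel, whenever the logarithmic cotangent bundle is nef; see \cite{AMP} for moduli of curves and \cite{AT} for locally symmetric varieties.

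In this paper we prove Conjecture \ref{conj}, together with its extension to large fundamental groups and to open manifolds. Throughout, $X$ is a connected Zariski open subset of a compact K\"ahler manifold $\Xb$, possibly equal to $\Xb$. A \emph{subvariety} of $X$ is the intersection of $X$ with an irreducible closed analytic subset of $\Xb$. Constructibility refers to finite stratifications defined by subvarieties.

\begin{defn}
Let $\rho:\pi_1(X)\to\Gamma$ be a homomorphism to a countable group. It is \emph{large} if $\pi_1(Z_{\rm reg})$ has infinite image in $\Gamma$ for every positive-dimensional subvariety $Z\subset X$ (compare \cite[Chapter 4]{Ko}). It is \emph{large at infinity} if, for every holomorphic map $g$ from the unit disc to $\Xb$ with $g^{-1}(\Xb\setminus X)=\{0\}$, a loop around $0$ has image of infinite order in $\Gamma$. When $\rho$ is the identity, we apply these terms to $\pi_1(X)$.
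\end{defn}

The second condition is empty when $X$ is compact. Our main result is the following.

\begin{thm}\label{thm_main}
Suppose that $\pi_1(X)$ is large and large at infinity. Then $\chi(X,\sP)\ge0$ for every perverse sheaf $\sP$ on $X$ with coefficients in a field of characteristic zero.
\end{thm}

\begin{cor}\label{cor_main}
Conjecture \ref{conj} is true, and so is the same statement for every compact K\"ahler manifold with large fundamental group. Every subvariety $Z$ of such a manifold satisfies $(-1)^{\dim Z}\chi_{IH}(Z)\ge0$.
\end{cor}

In particular, the representation can be dropped from the hypotheses of \cite[Theorems 1.7 and 1.9]{AW}. Theorem \ref{thm_main} follows from a vanishing theorem for the $L^2$-Betti numbers $b^{(2)}_i(\sP)$ attached to $\rho$, whose definition is recalled in Section \ref{sec_betti}. For this statement, largeness is also necessary.

\begin{thm}\label{thm_van}
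Let $\rho$ be large at infinity. Then $\rho$ is large if and only if $b_i^{(2)}(\sP)=0$ for all $i\ne0$ and all complex perverse sheaves $\sP$ on $X$. In that case $\chi(X,\sP)=b_0^{(2)}(\sP)$.
\end{thm}

\begin{remark}
Under their hypotheses, the methods of \cite{AW,DW} bound the contribution of each component of the characteristic cycle, and so apply to coefficients of positive characteristic as well. Our method does not. For such coefficients, the general case is left open here.
\end{remark}

Here is an outline of the proof. One cannot pass through Steinness of the covering space, which may fail \cite{OAI}, and a K\"ahler manifold need not have hyperplane sections. Let $\sP$ be a simple perverse sheaf which violates Theorem \ref{thm_van} and has support of minimal dimension. It is a local system on a dense open subset $U$ of its support, and we give this local system a pluriharmonic metric. Let $\tilde U$ be the $\Gamma$-covering of $U$. The highest nonzero $L^2$-cohomology of $\sP$ yields a class $y$ above the middle degree on $Y=(\tilde U\times\tilde U)/\Gamma$. The manifold $Y$ has infinite volume, while the diagonal has a neighbourhood of finite volume. This produces functions with a pole along the diagonal which are as close to plurisubharmonic as we wish. Largeness bounds the dimension of their polar sets, so that $y$ can be moved off them. Convexity of the Hodge norm then shows that inflating a tube around the diagonal does not increase the norm of $y$. Hence the harmonic representative of $y$ is arbitrarily small on the tube, and this contradicts Poincar\'e duality.

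The comparison of a small neighbourhood with an infinite covering goes back to Nori \cite{No} and Napier--Ramachandran \cite{NR}, and concentration of K\"ahler metrics along the diagonal to Demailly--P\u aun \cite{DP}. The convexity is an instance of the curvature properties of nilpotent orbits \cite{Sch}. Our regularization follows Kiselman, Demailly \cite{De1} and B\l ocki--Ko\l odziej \cite{BK}.

\section{Examples}\label{sec_ex}

Let $X$ be compact. If $\rho$ is not large, then a finite covering of the normalization of some positive-dimensional subvariety lifts to the $\Gamma$-covering $\tilde X$. This is impossible if $\tilde X$ is Stein, or if the K\"ahler form is exact on $\tilde X$. In particular, an aspherical compact K\"ahler manifold has large fundamental group. So does every compact K\"ahler manifold with a finite map to an aspherical one.

For open examples, suppose that $\tilde X$ is a bounded hyperconvex domain, such as a bounded symmetric domain or a Teichm\"uller space. Bounded holomorphic functions on a connected finite covering of $Z_{\rm reg}$ are constant, so $\rho$ is large. A holomorphic map from a punctured disc to $\tilde X$ extends over the puncture. The maximum principle, applied to a bounded plurisubharmonic exhaustion, shows that the centre maps into $\tilde X$. So $\rho$ is large at infinity, and both theorems apply.

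Some condition at infinity is needed. The complement $X$ of a point in an abelian surface has large fundamental group, but $\chi(X,\C_X[2])=-1$.

\section{$L^2$-Betti numbers}\label{sec_betti}

We refer to \cite[Chapter 6]{Lu} for dimension theory, and to \cite{Ey} for $L^2$-cohomology of constructible sheaves. Let $\sN\subset\ell^2(\Gamma)$ be the von Neumann algebra of $\Gamma$. Through $\rho$ it is a local system of right $\sN$-modules on $X$. For a constructible complex $\sF$, put
\[
H^i(\sF)=H^i(X,\sF\otimes_\C\sN),\qquad H^i_c(\sF)=H^i_c(X,\sF\otimes_\C\sN),\qquad b_i^{(2)}(\sF)=\dim_\sN H^i(\sF).
\]
An element $a$ of an $\sN$-module is \emph{null} if $ap_k=0$ for a sequence of projections $p_k$ increasing to $1$. A module has dimension zero exactly when all its elements are null \cite{Sau}, and we then call the module null. An \emph{almost isomorphism} is a map with null kernel and cokernel.

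A finite triangulation of $\Xb$ adapted to $X$ and $\sF$ computes $H^*_c(\sF)$ by a bounded complex of finitely generated free $\sN$-modules, whose ranks do not depend on $\Gamma$. The dual complex computes $H^*(\mathbb D\sF)$, where $\mathbb D$ is Verdier duality. Hence
\begin{equation}\label{eq_index}
\chi(X,\sF)=\sum(-1)^ib_i^{(2)}(\sF),\qquad \dim_\sN H^i_c(\sF)=b^{(2)}_{-i}(\mathbb D\sF).
\end{equation}
The form $\sum_\gamma n(\gamma)n'(\gamma)$ on $\sN$ gives a pairing $H^i_c(\sF)\times H^{-i}(\mathbb D\sF)\to\C$. Its kernel on either side consists of the null classes, because the common kernel of all $\sN$-linear forms on a finitely generated module is null \cite[Theorem 6.7]{Lu}.

The following notation will be used throughout. Let $Z\subset X$ be a subvariety of dimension $d$, and let $U\subset Z_{\rm reg}$ be dense and Zariski open. Choose a projective resolution $f:M\to\overline Z$ which is an isomorphism over $U$, such that $D=M\setminus U$ is a simple normal crossing divisor and $D_\infty=f^{-1}(\Xb\setminus X)$ is a union of components of $D$. Put $M'=M\setminus D_\infty$, and fix a K\"ahler form $\omega$ on $M$.

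\begin{lemma}\label{lem_infty}
If $\rho$ is large at infinity, then $H^i_c(\sF)\to H^i(\sF)$ is an almost isomorphism.
\end{lemma}

\begin{proof}
By induction on the support, we may take $\sF$ to be the derived direct image of a local system $V$ on some $U$ as above. Let $j:U\to M$ be the inclusion. It suffices to show that the stalks of $Rj_*(V\otimes\sN)$ along $D_\infty$ have null cohomology. Such a stalk is the Koszul complex of the commuting local monodromy operators. One of these is $T\otimes\gamma$, where $\gamma\in\Gamma$ has infinite order. Since $\gamma$ has no eigenvector in $\ell^2(\Gamma)$, the operator $T\otimes\gamma-1$ is injective. By additivity of dimension it is an almost isomorphism, and the claim follows.
\end{proof}

\section{Hodge norms and convexity}\label{sec_hodge}

Let $(V,\nabla)$ be a flat bundle on a complex manifold $Y$ of dimension $n$. A Hermitian metric $h$ splits $\nabla$ into a unitary connection $\partial+\bar\partial$ and a self-adjoint one-form $\Psi_h=\theta+\theta^*$, with $\theta$ of type $(1,0)$. Put $D''=\bar\partial+\theta$ and $D'=\nabla-D''$. In this section $h$ is \emph{pluriharmonic}, that is, $(D'')^2=0$.

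For a K\"ahler form $\Omega$, let $|\alpha|_\Omega$ be the $L^2$-norm of a $V$-valued form, and put
\[
\|\alpha\|_\Omega=\inf\{|\alpha+\nabla u|_\Omega: u \text{ smooth with compact support}\}.
\]
Suppose that $\Omega$ is complete. The reduced $L^2$-cohomology $H^*(\Omega)$ is the space of closed $L^2$-forms modulo those with $\|\alpha\|_\Omega=0$. The latter include all $L^2$-forms with an $L^2$-primitive. The space $H^*(\Omega)$ depends only on the quasi-isometry class of $\Omega$, and bounded closed forms act on it by wedge product. We call two complete K\"ahler forms \emph{equivalent} if they are quasi-isometric and differ by the differential of a bounded form. They then act by the same operator.

The K\"ahler identities hold for $D'$ and $D''$ \cite[Section 2]{Si}, and on a complete manifold they have the usual consequences \cite{Gr}. Every class has a unique harmonic representative. This representative realizes $\|\cdot\|_\Omega$ and is killed by $D'$ and $D''$. The pointwise isomorphism $\Omega^m$ from degree $n-m$ to degree $n+m$ identifies the harmonic forms of these degrees, and there is an orthogonal Lefschetz decomposition.

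Let $C$ act by $i^{p-q}$ on forms of type $(p,q)$, and for forms of complementary degrees put
\[
Q(\alpha,\beta)=\int_Y h(\alpha\wedge C\beta).
\]
If $D'\beta=D''\beta=0$, then $h(\,\cdot\,,C\beta)$ is a closed $V^*$-valued form. As $Q$ is Hermitian up to sign, its restriction to the $L^2$-forms killed by $D'$ and $D''$ descends to $H^*(\Omega)$. The resulting form depends only on the quasi-isometry class of $\Omega$, and bounded closed real $(1,1)$-forms are self-adjoint for it. For a primitive class $x$ of degree $k\le n$ and $0\le j\le n-k$, the pointwise Hodge--Riemann relations give
\begin{equation}\label{eq_HR}
\|\Omega^jx\|^2_\Omega=c\,(-1)^{k(k+1)/2}\,Q(x,\Omega^{n-k}x),\qquad c=c(n,k,j)>0 .
\end{equation}
Thus the norm is determined by $Q$ and the Lefschetz operator, which proves:

\begin{lemma}\label{lem_equiv}
Equivalent complete K\"ahler forms define the same norm on cohomology.
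\end{lemma}

\begin{lemma}\label{lem_convex}
Let $\Omega_\lambda=\Omega+\lambda N$, for $\lambda$ in an open interval, be mutually quasi-isometric complete K\"ahler forms. Let $y\ne0$ be a class of degree $n+m$, where $m\ge0$, which is killed by every $\Omega_\lambda$. Then $\log\|y\|_{\Omega_\lambda}$ is a convex function of $\lambda$. If it is constant and $m\ge2$, then $x=\Omega_\lambda^{-m}y$ satisfies $Nx=0$ and is independent of $\lambda$.
\end{lemma}

\begin{proof}
The class $x=\Omega_\lambda^{-m}y$ is primitive. Choose the sign of $Q$ so that $G(\lambda)=Q(x,y)$ is positive. By \eqref{eq_HR}, $G$ is a constant multiple of $\|y\|^2_{\Omega_\lambda}$. It is constant if $m=0$, so assume $m\ge1$.

Fix $\lambda$ and write $L=\Omega_\lambda$. Since $L^mNx=Ny=0$, the Lefschetz decomposition of $Nx$ is $w_0+Lw_1$ with $w_0,w_1$ primitive, and $w_0=0$ if $m=1$. The form $(u,v)=Q(L^mu,v)$ is positive definite on primitive classes of degree $n-m$. For $m\geq 2$, the sign in \eqref{eq_HR} is opposite in degree $n-m+2$. So $q=-Q(L^{m-2}w_0,w_0)$ is positive unless $w_0=0$. Put $q=0$ for $m=1$. Differentiating the inverse of $\Omega_\lambda^m$ gives $G'=-m(w_1,x)$ and
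\[
G''=2m^2(w_1,w_1)-m(m-1)\big((w_1,w_1)-q\big)=m(m+1)(w_1,w_1)+m(m-1)q .
\]
As $G=(x,x)$, the Cauchy--Schwarz inequality gives $GG''\ge(G')^2$. If $G''=0$ and $m\ge2$, then $w_0=w_1=0$.
\end{proof}

\section{Harmonic metrics and intersection cohomology}\label{sec_harm}

We normalize $d^c$ by $d^c\log|z|=d\arg z$. Fix a smooth non-increasing function $\zeta$ on $\R$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[3/2,\infty)$. Let $s_i$ be a section defining the component $D_i$ of $D$, and put $t_i=-\log|s_i|^2$. If the norms $|s_i|$ are small, then
\begin{equation}\label{eq_poincare}
\omega_P=\omega-\sum dd^c\log t_i=\omega'+\sum t_i^{-2}\,dt_i\wedge d^ct_i,\qquad \omega/2\le\omega'\le2\omega .
\end{equation}
This \emph{Poincar\'e metric} on $U$ is complete, with finite volume and bounded curvature.

A pluriharmonic metric on $U$ is \emph{tame} if the characteristic polynomial of $\theta$, evaluated on logarithmic vector fields, extends holomorphically over $D$. It is \emph{purely imaginary} if moreover the residues of $\theta$ have purely imaginary eigenvalues. For projective $M$, the next result is due to Jost--Zuo \cite{JZ} and Mochizuki \cite{Mo1}. Since we need the K\"ahler case, we include a proof, following their strategy of subtracting the divergent part of the energy.

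\begin{prop}\label{prop_metric}
Every irreducible complex local system $V$ on $U$ has a tame purely imaginary pluriharmonic metric.
\end{prop}

\begin{proof}
Norms of forms refer to $\omega_P$. Near $D_i$, the local monodromy $T_i$ is a flat automorphism of $V$. Let $S_i$ act by $-(\log|\mu|)/2\pi$ on its generalized $\mu$-eigenspace. Let $f_i$ be a smooth function of $t_i$ which equals $\log|s_i|$ near $D_i$ and is constant outside a small neighbourhood of $D_i$.

Filter $V$ near $D_i$ by the flat subbundles $V_{\le\lambda}=\bigoplus_{\lambda'\le\lambda}\ker(S_i-\lambda')$. Given a metric $h$, let $S_i^h$ act by $\lambda$ on the orthogonal complement of $V_{<\lambda}$ in $V_{\le\lambda}$. Put
\[
\Phi_h=\Psi_h-\sum_iS_i^h\,d^cf_i,\qquad \alpha_i(h)=\tr(S_i^h\Psi_h).
\]
The form $\alpha_i(h)$ is a fixed linear combination of the forms $\Psi$ of the flat line bundles $\det(V_{\le\lambda}/V_{<\lambda})$. So it is closed, and $\alpha_i(h)-\alpha_i(h')$ is the differential of a function which vanishes wherever $h=h'$.

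\emph{Step 1: a metric $h_0$ with $\Phi_{h_0}\in L^2$.} Cover $M$ by finitely many coordinate polydiscs adapted to $D$, with a partition of unity $\zeta_a$. We may take $f_i$ constant on $\supp\zeta_a$ whenever $D_i$ misses the $a$-th polydisc. On each polydisc, decompose $V$ into joint generalized eigenspaces of the $T_i$. In each of these, choose a flat multivalued basis $e_1,e_2,\dots$ in which the $T_i$ are upper triangular. Put $t=\sum t_i$. Define $h_a$ by declaring the single-valued sections
\[
t^{-k}\exp\Big(-\sum_i\frac{\arg z_i}{2\pi}\log T_i\Big)e_k
\]
to be orthonormal. The $S_i$ are self-adjoint for $h_a$, and the nilpotent parts of the $\log T_i$ have norm $O(1/t)$. Hence $\Phi_{h_a}$ is bounded. Equivalently, $\tilde\nabla h_a=O(h_a)$ for the connection $\tilde\nabla=\nabla-\sum S_id^cf_i$. On overlaps we have $h_a\le Ct^Kh_{a'}$ for some $K$.

Let $h_0=\sum\zeta_a^kh_a$ with $k>2K$. It also makes the $S_i$ self-adjoint. On each vector,
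\[
\zeta_a^{k-1}h_a\le h_0^{1-1/k}h_a^{1/k}\le Ct^{K/k}h_0 .
\]
So $\tilde\nabla h_0=O(t^{K/k}h_0)$, and $\Phi_{h_0}=O(t^{K/k})$ is square integrable.

\emph{Step 2: a harmonic metric $h$ with $\Phi_h\in L^2$.} We have
\[
|\Phi_h|^2=|\Psi_h|^2-2\sum_i\langle\alpha_i(h),d^cf_i\rangle+\sum_{i,j}\tr(S_i^hS_j^h)\langle df_i,df_j\rangle .
\]
In the last sum, the terms with $i=j$ do not depend on $h$. The others are bounded independently of $h$. Indeed, near $D=\{z_1\cdots z_l=0\}$, write \eqref{eq_poincare} in the coframe $\partial t_1,\dots,\partial t_l,dz_{l+1},\dots,dz_d$. An entry of $\omega'$ acquires a factor $O(|z_i|)$ for each index $i\le l$. Inverting the matrix shows that $\langle dt_i,dt_j\rangle$ is bounded for $i\ne j$. Finally, $d^cf_i$ is coclosed, so the integral of the middle sum over a compact domain depends only on the boundary values of $h$.

Exhaust $U$ by smooth compact domains $U_k$. Let $h_k$ be the harmonic metric on $U_k$ which minimizes $\int|\Psi_h|^2$ with boundary values $h_0$ \cite{Co}. By the preceding paragraph,
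\[
\int_{U_k}|\Phi_{h_k}|^2\le\int_U|\Phi_{h_0}|^2+C .
\]
So the $h_k$ have locally bounded energy, and hence locally bounded gradient. Since $V$ is irreducible, a subsequence converges after multiplication by constants, as in \cite{Co}. The limit $h$ is harmonic, and $\Phi=\Phi_h$ is square integrable.

\emph{Step 3: $h$ is pluriharmonic.} We may assume $d\ge2$. Let $J$ act on one-forms by $Jdf=d^cf$, and put $\eta=\tr(\Psi_h\wedge J\Psi_h)$. By the Siu--Sampson formula \cite{Sam}, $dd^c\eta\wedge\omega_P^{d-2}$ has a fixed sign and vanishes only where $(D'')^2=0$. So it suffices to show that
\[
\int dd^c\zeta_R\wedge\eta\wedge\omega_P^{d-2}\longrightarrow0\quad\text{as }R\to\infty,\qquad\text{where }\zeta_R=\prod_i\zeta(t_i/R).
\]
Now
\[
\eta=\tr(\Phi\wedge J\Phi)+\sum_j d^cf_j\wedge\tr(S^h_jJ\Phi)-\sum_j\alpha_j(h)\wedge df_j ,
\]
and the last sum is closed, so it contributes nothing. The forms $dd^c\zeta_R$ are uniformly bounded, and their supports leave every compact set. Since $\Phi\in L^2$, it remains to bound $dd^c\zeta_R\wedge d^cf_j$ in $L^2$. The terms containing some $dd^ct_i$ are pointwise bounded, and the term containing $dt_j\wedge d^ct_j$ vanishes. Each other term is $O(t_j)$ and is supported in $\{t_i\ge R,\ t_j\le2R\}$ for some $i\ne j$. Its squared norm is therefore $O(R^{-1}\cdot R)$.

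\emph{Step 4: behaviour along $D$.} For a logarithmic vector field $v$ we have $|\theta(v)|\le C(1+|\Phi|)$. So the $k$-th coefficient $c_k$ of the characteristic polynomial of $\theta(v)$ is a holomorphic function with $|c_k|^{2/k}$ integrable for the Poincar\'e volume. It therefore extends over $D$. Near a general point of $D_i$, take $v=z_i\partial/\partial z_i$. Then
\[
|\theta(v)+\theta(v)^*|\le C(|z_i|+|\Phi|/t_i).
\]
On almost every transversal disc $\Phi$ is square integrable, so the right side tends to $0$ along a sequence converging to the centre. Hence the eigenvalues of the residue are purely imaginary.
\end{proof}

Let $IC(V)$ be the intersection complex on $M$, normalized to equal $V$ on $U$. We use the following results. They also apply to $V^*$, with the dual metric.

\begin{thm}[Mochizuki, Sabbah]\label{thm_moch}
Let $V$ have a tame purely imaginary pluriharmonic metric.
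\begin{enumerate}
\item $\Psi_h(v)$ is bounded for every smooth logarithmic vector field $v$ on $(M,D)$.
\item Let $\sL(V)$ be the complex of fine sheaves on $M$ of those $V$-valued forms $\alpha$ for which $\alpha$ and $\nabla\alpha$ are $L^2$ for $h$ and $\omega_P$, locally on $M$. Then $\sL(V)\simeq IC(V)$, by an isomorphism extending the natural one on $U$.
\item The middle extension of $V[d]$ to $\overline Z$ is a direct summand of $Rf_*IC(V)[d]$.
\end{enumerate}
\end{thm}

Part (1) is Simpson's main estimate in the form given in \cite{Mo1}. Parts (2) and (3) are \cite[Theorems 1.3 and 1.7]{Mo2} at twistor parameter $1$, where a purely imaginary pure twistor module specializes to a sum of minimal extensions \cite{Sab,Mo1}.

Put $IH^k(V)=H_c^k(M',IC(V)\otimes\sN)$. It is computed by the compactly supported sections of $\sL(V)\otimes_\C\sN$ over $M'$. These are $L^2$-forms on the $\Gamma$-covering $\tilde U$ of $U$. So $IH^k(V)$ maps to the reduced $L^2$-cohomology $H^k(\omega_P)$ of $\tilde U$.

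\begin{lemma}\label{lem_HL}
Let $\rho$ be large at infinity. A class in $IH^k(V)$ is null if and only if its image in $H^k(\omega_P)$ is zero. Moreover, $\omega^r:IH^{d-r}(V)\to IH^{d+r}(V)$ is an almost isomorphism.
\end{lemma}

\begin{proof}
Null classes have zero image, because $p_k\to1$ strongly. The wedge product maps $\sL(V)\otimes\sL(V^*)$ to currents on $M$. It induces the duality pairing of intersection complexes, since that pairing is determined by its restriction to $U$. So a class with zero image pairs trivially with $IH^{2d-k}(V^*)$, and it is null by duality and Lemma \ref{lem_infty}.

The forms $\omega$ and $\omega_P$ act on $H^*(\omega_P)$ by the same operator. Hence $\omega^r$ has null kernel on $IH^{d-r}(V)$ and on $IH^{d-r}(V^*)$. Since $\dim_\sN IH^{d\pm r}(V)=\dim_\sN IH^{d\mp r}(V^*)$, the cokernels are null too.
\end{proof}

\section{Almost plurisubharmonic functions}\label{sec_psh}

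In this section, $B^\circ$ is the complement of a simple normal crossing divisor in a compact K\"ahler manifold of dimension $n$, and $A$ is a Poincar\'e metric on it. Let $Y\to B^\circ$ be a connected covering of infinite degree. As usual, $u$ is called $cA$-psh if it is quasi-plurisubharmonic with $dd^cu\ge-cA$.

\begin{prop}\label{prop_psh}
Let $\varrho:Y\to[0,1]$ be a Lipschitz function such that $\ell=\log\varrho^2$ is $C_0A$-psh for some $C_0$ and has support of finite volume. For every $\delta>0$, there are a closed analytic set $W\subsetneq Y$ and a function $\psi\le0$ such that:
\begin{enumerate}
\item $\psi$ is smooth on $Y\setminus W$, satisfies $dd^c\psi\ge-\delta A$ there, and tends to $-\infty$ along $W$;
\item $\psi\le\ell+C_1$ for some constant $C_1$;
\item $\psi$ is constant outside a closed set which contains $W$ and is proper over $B^\circ$;
\item the irreducible components of $W$ of maximal dimension have finite volume.
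\end{enumerate}
\end{prop}

\begin{proof}
It suffices to obtain (1) with a fixed multiple of $\delta$, and we may assume $\delta\le C_0$. As $Y$ is complete with bounded curvature, it has a smooth exhaustion function $\varsigma\geq 0$ with bounded gradient and Hessian \cite{Ta}. If $R_k$ increases fast enough, the compactly supported functions $\beta_k=-k\zeta(\varsigma/R_k)$ are $\delta A$-psh and decrease to $-\infty$.

\emph{Step 1: an envelope.} Let $g_k=\max(2\ell,\beta_k)$, and let $u_k$ be the largest $\delta A$-psh function below $g_k$. Then $\beta_k\le u_k\le0$, so $u_k$ is bounded with compact support. We use two standard facts of Bedford--Taylor theory \cite{GZ}. First, $(\delta A+dd^cu_k)^n$ is carried by $\{u_k=g_k\}$. Second, if $v\le v'$ are bounded psh functions, then $(dd^cv)^n\le(dd^cv')^n$ on $\{v=v'\}$.

Thus $(\delta A+dd^cu_k)^n\le(2C_0A+dd^cg_k)^n$ everywhere. Outside $\supp\ell$, it is at most the restriction of $(\delta A)^n$ to $\{u_k=0\}$. Integrate over a large compact set and apply Stokes' theorem to $u_k$ and to $g_k$. This gives
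\[
\int_{\{u_k<0\}}(\delta A)^n\le\int_{\supp\ell}(2C_0A)^n .
\]
The $u_k$ decrease to a function $u\le2\ell$ for which $\{u<0\}$ has finite volume. Since $Y$ has infinite volume, $u\not\equiv-\infty$. So $u$ is $\delta A$-psh.

\emph{Step 2: regularization.} Poincar\'e metrics have quasi-coordinates \cite{Kob}, and these lift to $Y$. So there are a constant $\Lambda\ge1$ and a locally finite family of local biholomorphisms $F_j:\{|z|<3\}\to Y$ with
\[
\Lambda^{-2}dd^c|z|^2\le F_j^*A\le\Lambda^2dd^c|z|^2,
\]
which distort lengths by a factor of at most $\Lambda$, and for which the images of $\{|z|<1\}$ cover $Y$.

By Siu's theorem, the Lelong numbers $\nu(u,p)$ take countably many values, and their upper level sets are analytic. Choose $0<c<\min(\delta,1)$ different from all these values, and let $W=\{\nu(u,\cdot)\ge c\}$. Choose $r_0<1$ with $5\delta\Lambda^2r_0\le c/4$. The function $v_j=u\circ F_j+\delta\Lambda^2|z|^2$ is psh. For $|z|<2$ and $p\in Y$, put
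\begin{align*}
w_j(z)&=\inf_{0<r\le r_0}\Big(\sup_{|z'-z|\le r}v_j(z')-c\log\frac r{r_0}\Big)-\delta\Lambda^2|z|^2-c,\\
u^c(p)&=\inf_{0<r\le r_0}\Big(\sup_{B(p,r)}u-c\log\frac r{r_0}\Big).
\end{align*}
Then $w_j\le0$, and $w_j$ is $\delta\Lambda^4F_j^*A$-psh by Kiselman's minimum principle. The supremum of $v_j$ is continuous in $(z,r)$ and convex in $\log r$, and its slope tends to the Lelong number as $r\to0$. Hence $w_j$ is finite and continuous off $F_j^{-1}(W)$, and has positive Lelong numbers along it. Comparing coordinate balls with metric balls gives $|w_j-u^c\circ F_j|\le c(2+\log\Lambda)$.

Let $r_1=r_0/(e\Lambda)$, and let $G_0$ be the set of $p$ with $B(p,r_1)\subset\{u<0\}$. If $F_j(z)\notin G_0$, then the supremum of $v_j$ is within $c/4$ of $\delta\Lambda^2|z|^2$ for $r_0/e\le r\le r_0$. Its slope is therefore at most $c/2$ for $r\le r_0/e$. Thus $|w_j(z)|\le2c$, and $F_j(z)\notin W$. Replace $w_j$ by $0$ whenever the image of $F_j$ misses $G_0$. We still have $|w_j-u^c\circ F_j|\le\eta$ for all $j$, where $\eta=c(4+\log\Lambda)$. Define
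\[
\psi_0(p)=\max\big\{w_j(z)-3\eta\big(1-\zeta(|z|)\big): F_j(z)=p,\ |z|<2\big\}.
\]
Terms with $|z|\ge3/2$ do not affect the maximum. So $\psi_0\le0$ is $\delta'A$-psh, where $\delta'$ is a multiple of $\delta$ depending only on $\Lambda$ and $n$. It is continuous off $W$, has positive Lelong numbers on $W$, and vanishes at distance more than $6\Lambda$ from $G_0$. Since $\varrho$ is Lipschitz and $u\le4\log\varrho$, the choice $r=r_0\varrho(p)$ gives $u^c\le(4-c)\log\varrho+C$. Hence $\psi_0\le\ell+C$.

Let $G$ be the closed $(6\Lambda+1)$-neighbourhood of $G_0$. Take a maximal $2r_1$-separated subset of $G_0$. The $r_1$-balls around its points are disjoint and lie in $\{u<0\}$, and concentric balls of a fixed larger radius cover $G$. By volume comparison, $G$ has finite volume. Over a compact subset of $B^\circ$ the volumes of the $r_1$-balls are bounded below, so there are finitely many centres. Hence $G$ is proper over $B^\circ$. Richberg's theorem lets us smooth $\psi_0$ on $Y\setminus W$, with bounded error and a further loss of $\delta A$, without changing it outside $G$. After subtracting a constant, we get (1), (2) and (3).

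\emph{Step 3: the volume of $W$.} Let $q$ be the codimension of $W$, and put
\[
\Theta_k=\big(\delta'A+dd^c\max(\psi_0,\beta_k)\big)^q .
\]
By Stokes' theorem, $\int_G\Theta_k\wedge A^{n-q}=\int_G(\delta'A)^q\wedge A^{n-q}$, which is finite. The unbounded locus of $\psi_0$ has codimension $q$, so $\Theta_k$ converges to $\Theta=(\delta'A+dd^c\psi_0)^q$ \cite[III.4]{De2}. This current has finite mass in the interior of $G$, and has positive Lelong numbers along $W$. It therefore dominates a positive multiple of each component of $W$ of codimension $q$ \cite[III.7--8]{De2}. This proves (4).
\end{proof}

\section{Intersection with the diagonal}\label{sec_diag}

We return to the notation of Section \ref{sec_harm}, with $d\geq 1$ and a tame purely imaginary pluriharmonic metric on $V$. This section is devoted to the following statement.

\begin{prop}\label{prop_key}
Let $\rho$ be large, and let $r\ge1$. Let
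\[
b\in H_c^{d+r}(U,V\otimes\sN),\qquad b'\in H_c^{d+r}(U,V^*\otimes\sN)
\]
satisfy $\omega b=0$ and $\omega b'=0$. Suppose that their images in $IH^{d+r}$ are $\omega^ra$ and $\omega^ra'$, where $a\in IH^{d-r}(V)$ and $a'\in IH^{d-r}(V^*)$. Then $\int_{\tilde U}a\wedge b'=0$.
\end{prop}

We denote these classes and forms representing them by the same letters, with $b$ and $b'$ smooth and compactly supported over $U$.

Let $B$ be obtained from $M\times M$ by successively blowing up $D_i\times D_i$ for the components $D_i$ of $D_\infty$. The complement of $U\times U$ in $B$ is a simple normal crossing divisor. Let $\omega_1,\omega_2$ be the pullbacks of $\omega$ by the two projections $p_1,p_2$. Choose a K\"ahler form $\omega_B$ which differs from $\omega_1+\omega_2$ by curvature forms of the exceptional divisors, and let $A$ be the associated Poincar\'e metric on $U\times U$. Over each compact subset of $M'\times M'$, the metric $A$ is quasi-isometric to the product of the metrics $\omega_P$, and $A-\omega_1-\omega_2$ is the differential of a bounded form.

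Let $Y=(\tilde U\times\tilde U)/\Gamma$, a covering of $U\times U$. It contains the diagonal $\Delta\cong U$, and carries the pluriharmonic bundle $\V=p_1^*V\otimes p_2^*V^*$. For forms $\alpha,\beta$ with coefficients in $V\otimes\sN$ and $V^*\otimes\sN$, put
\[
\alpha\boxtimes\beta=\sum_{\gamma\in\Gamma}(\gamma,\gamma)^*(p_1^*\alpha\wedge p_2^*\beta).
\]
On coefficients this is a convolution of two elements of $\sN$, which lies in $\sN\subset\ell^2(\Gamma)$. So $\alpha\boxtimes\beta$ is an $L^2$-form on $(Y,A)$ if $\alpha$ and $\beta$ are $L^2$ with compact support in $M'$. Put
\[
m=2r,\qquad\kappa=\binom{2r}{r},\qquad y=b\boxtimes b',\qquad\mu=a\boxtimes b' .
\]
The form $y$ has degree $2d+m$, and $\mu$ has degree $2d=\dim Y$. The hypotheses give $A^m(a\boxtimes a')=\kappa y$ and $\omega_2^r(a\boxtimes a')=\mu$ in $H^*(A)$. Therefore
\begin{equation}\label{eq_mu}
\mu=\kappa\,\omega_2^r\,A^{-m}y\quad\text{in }H^{2d}(A).
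\end{equation}
Call a form on $Y$ \emph{interior} if it is smooth, $L^2$, and supported over a compact subset of $U\times U$. Then $y$ is interior, and $A\wedge y$ has an interior primitive.

\subsection*{The tubes}
The closure $\overline\Delta$ of the diagonal in $B$ is isomorphic to $M$. Let $z',z$ be the same adapted coordinates on the two factors. Near $\overline\Delta$, the manifold $B$ has coordinates $(z,w)$, where $w_i=z_i'/z_i-1$ if $z_i$ defines a component of $D_\infty$, and $w_i=z'_i-z_i$ otherwise. A small neighbourhood $\sT$ of $\overline\Delta$ is a ball bundle over $M$ via $p_2$, and its part over $M'$ is $\sT\cap(M'\times M')$. The covering $Y$ extends over $M'\times M'$. So $\sT\cap(U\times U)$ lifts to a neighbourhood of $\Delta$ in $Y$.

Let $E$ be the normal bundle of $\overline\Delta$, with a Hermitian metric. A partition of unity gives a section $\sigma$ of $p_2^*E$ on $\sT$ which is locally of the form $Gw$, where $G$ is a smooth invertible matrix equal to $1$ on $\overline\Delta$. Choose $\varrho:\sT\to[0,1]$ equal to $|\sigma|$ near $\overline\Delta$, smooth and positive off $\overline\Delta$, and equal to $1$ outside a compact set. We view $\varrho$ as a function on $Y$, equal to $1$ outside the lift of $\sT$. Locally $|\sigma|$ is the norm of the holomorphic vector $w$ for a smooth metric. So $\ell=\log\varrho^2$ satisfies $dd^c\ell\ge-C\omega_B$.

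Let $s$ be the pullback by $p_2$ of a section defining $D$, with $|s|\le1$. For $0<\varepsilon\le1$ and $t>0$, put
\[
\varphi_\varepsilon=\log(\varrho^2+\varepsilon^2|s|^2),\qquad\Omega_{t,\varepsilon}=A+t\,dd^c\varphi_\varepsilon,\qquad\Omega_t=\Omega_{t,1},\qquad\sT_\varepsilon=\{\varrho\le\varepsilon|s|\}\subset Y .
\]
Where $p_2$ takes values in a fixed compact subset of $U$, the first and second derivatives of $\varphi_1$ are bounded, so that $\Omega_t\to A$ uniformly there as $t\to0$.

\begin{lemma}\label{lem_tube}
There is $t_0\le1/2$ such that the following hold for $0<t<t_0$.
\begin{enumerate}
\item The forms $\Omega_{t,\varepsilon}$ are at least $\frac34A$ and are mutually quasi-isometric. For fixed $t$ they are equivalent.
\item For small $\varepsilon$ there is a closed $\V^*$-valued form $\tau_\varepsilon$, supported in $\sT_\varepsilon$, such that
\[
\int_Y\mu\wedge\tau_\varepsilon=\pm\int_{\tilde U}a\wedge b' .
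\]
Its $L^2$-norm for $\Omega_{t,\varepsilon}$ is bounded independently of $\varepsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $q=\ell-\log|s|^2$ and $\lambda=\varrho^2/(\varrho^2+\varepsilon^2|s|^2)$. Choose $C$ with $\Theta=dd^cq+C\omega_B\ge0$. Uniformly in $\varepsilon$,
\[
dd^c\varphi_\varepsilon=\lambda\Theta+\lambda(1-\lambda)\,dq\wedge d^cq+O(\omega_B).
\]
Changing $\varepsilon$ multiplies $\lambda$ and $1-\lambda$ by bounded factors, and changes $d\varphi_\varepsilon$ by $O(\lambda(1-\lambda))\,dq$. This proves (1).

For small $\varepsilon$, the map $\xi=\sigma/(\varepsilon s)$ identifies $\sT_\varepsilon$ with the unit ball bundle of $E(-D)$ over $U$. Locally $\xi=G\hat w$, where $\hat w=w/(\varepsilon s)$ is holomorphic. Since $\varphi_\varepsilon=\log(1+|\xi|^2)+\log\varepsilon^2|s|^2$, the form $\Omega_{t,\varepsilon}$ is comparable to $A+dd^c|\hat w|^2$ on $\sT_\varepsilon$, uniformly in $\varepsilon$. If $z_i$ defines a component of $D$, then on $\sT_\varepsilon$ we have $z_i'/z_i=1+O(\varepsilon)$, and the differential of $z_i'/z_i$ is $O(|dz|+|d\hat w|)$. Hence $\Omega_{t,\varepsilon}$ is uniformly comparable there to $p_2^*\omega_P+dd^c|\hat w|^2$. In particular, the volume of $\sT_\varepsilon$ and the differential of $\xi$ are uniformly bounded.

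The evaluation map $\V|_\Delta\to\C$ extends to a flat section $\tr$ of $\V^*$ on $\sT_\varepsilon$. It is uniformly bounded, by Theorem \ref{thm_moch}(1) and the estimate for $z_i'/z_i$. Let $\tau$ be a Thom form of the bundle $E(-D)$ on $M$, supported in the open unit ball bundle. Then $\tau_\varepsilon=\xi^*\tau\otimes\tr$ has bounded norm. As $b'$ has compact support in $U$, the Thom isomorphism gives the formula for $\int\mu\wedge\tau_\varepsilon$.
\end{proof}

\subsection*{The norm of $y$}
Since $\rho$ is large, the component of $Y$ containing $\Delta$ is an infinite covering of $U\times U$. We may apply Proposition \ref{prop_psh} to it, and extend $\psi$ to the other components by the constant in (3).

\begin{lemma}\label{lem_dim}
The set $W$ of Proposition \ref{prop_psh} has dimension at most $d$.
\end{lemma}

\begin{proof}
Let $W_0$ be a component of maximal dimension. It is finite over $U\times U$, and its image is an analytic set of finite volume for $\omega_1+\omega_2$. By Bishop's theorem \cite{Bi}, the closure of the image in $M\times M$ is analytic. Suppose that $\dim W_0>d$. Then a nonempty fibre of $p_2:W_0\to U$ has positive dimension. A component of maximal dimension of this fibre lies in $\tilde U$, and is finite over a positive-dimensional subvariety $F$ of $U$. So $\pi_1(F_{\rm reg})$ has finite image in $\Gamma$, contrary to largeness.
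\end{proof}

\begin{lemma}\label{lem_norm}
For $0<t<t_0$ we have $\|y\|_{\Omega_t}=\|y\|_A$. Moreover, given $\eta>0$, for all small $\varepsilon$ there is a K\"ahler form $\Omega$ equivalent to $\Omega_t$ with the following properties. On $\sT_\varepsilon$ it lies between $\frac12\Omega_{t,\varepsilon}$ and $2\Omega_{t,\varepsilon}$. The $\Omega$-harmonic representative of $y$ has squared norm at most $\eta$ on $\sT_\varepsilon$.
\end{lemma}

\begin{proof}
Let $\widetilde\max$ denote a regularized maximum, equal to the maximum when its arguments differ by at least $1$. For each $R$, the function $\widetilde\max(\varphi_1,-R)$ has bounded first and second derivatives with respect to $\omega_B$. So $A+t\,dd^c\,\widetilde\max(\varphi_1,-R)$ is equivalent to $A$. For large $R$, it equals $\Omega_t$ on the support of any given interior form $y+\nabla u$. Lemma \ref{lem_equiv} gives
\begin{equation}\label{eq_lower}
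\|y\|_A\le\|y\|_{\Omega_t}.
\end{equation}

For the reverse inequality, choose $\delta\le1/4$ with $(1-3\delta)^{-m}\|y\|_A^2<\|y\|^2_A+\eta$. Take $\psi$ and $W$ for this $\delta$.

\emph{Step 1: moving $y$ off $W$.} The support of an interior form meets $W$ in a compact set, and $H^k_c(W,\V)=0$ for $k>2d$ by Lemma \ref{lem_dim}. So an interior form of degree greater than $2d$ which is closed near $W$ agrees near $W$ with the differential of a compactly supported form.

Choose $y_0=y+\nabla u_0$, with $u_0$ compactly supported, such that $|y_0|_A$ is close to $\|y\|_A$. Write $y_0=\nabla u$ near $W$, with $u$ compactly supported. Since $W$ has real codimension at least $2$, there are smooth functions $g$ equal to $1$ near $W\cap\supp u$ with arbitrarily small Sobolev norm. Then $y_1=y_0-\nabla(gu)$ vanishes near $W$, and we can arrange that
\[
(1-3\delta)^{-m}|y_1|_A^2<\|y\|_A^2+\eta .
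\]
An interior primitive of $A\wedge y_1$ is closed near $W$. After correcting it by an exact form, we may assume that it vanishes near $W$.

\emph{Step 2: monotonicity.} Put $\psi_1=\psi-\log(1-\psi)$. On $Y\setminus W$ we have
\[
N:=3\delta A+dd^c\psi_1\ge\delta A+(1-\psi)^{-2}d\psi\wedge d^c\psi .
\]
So $N$ is a complete K\"ahler form on $Y\setminus W$, and the forms $(1-3\delta)A+\lambda N$ with $\lambda>0$ are all quasi-isometric to it. On the support of an interior form vanishing near $W$, the function $\psi_1$ is constant outside a compact subset of $Y\setminus W$. Hence $y_1$ defines a class in $H^*(N)$. This class is killed by $A$, by Step 1. It is killed by $N$ as well, since $dd^c\psi_1\wedge y_1=\nabla(d^c\psi_1\wedge y_1)$.

By Lemma \ref{lem_convex}, the function $\|y_1\|^2_{(1-3\delta)A+\lambda N}$ is convex for $\lambda>0$. It is $O(\lambda^{-m})$ as $\lambda\to\infty$, so it is non-increasing. Its limit as $\lambda\to0$ is at most $(1-3\delta)^{-m}|y_1|^2_A$. Taking $\lambda=1$, we find $y'=y_1+\nabla u'$, with $u'$ compactly supported in $Y\setminus W$, such that
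\begin{equation}\label{eq_upper}
|y'|^2_{A+dd^c\psi_1}<\|y\|_A^2+\eta .
\end{equation}

\emph{Step 3: gluing.} Choose $R\geq 0$ with $\psi_1+R\ge3$ on $\supp y'$. We may assume that $C_1\ge0$ in Proposition \ref{prop_psh}. Choose a smooth function $\beta\ge0$ on $U\times U$ with $-A/4\le dd^c\beta\le A/4$, which vanishes near the image of $\supp y'$ and equals $R+C_1+2$ outside a compact set $K$. A slowly varying function of an exhaustion will do. Put
\[
\varphi=\widetilde\max(\psi_1+R,\ t\varphi_\varepsilon+\beta),\qquad\Omega=A+dd^c\varphi .
\]
The function $\varphi$ is smooth on $Y$, and $\Omega\ge A/2$. Near $\supp y'$ we have $\varphi=\psi_1+R$. Since $\psi_1\le\ell+C_1$ and $\ell\le\varphi_\varepsilon$,
\[
\psi_1+R-t\varphi_\varepsilon\le(1-t)\ell+C_1+R .
\]
We have $\ell\le0$ everywhere, and $\ell\le2\log\varepsilon$ on $\sT_\varepsilon$. Hence $\varphi=t\varphi_\varepsilon+\beta$ outside the preimage of $K$, and also on $\sT_\varepsilon$ once $\varepsilon$ is small. For such $\varepsilon$, the tube misses $\supp y'$, and $\Omega$ satisfies the required bounds on it.

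The function $\varphi-t\varphi_\varepsilon$ is constant outside the preimage of $K$. Over $K$, it is pulled back from $U\times U$ outside a compact subset of $Y$. So its first and second derivatives are bounded, and $\Omega$ is equivalent to $\Omega_{t,\varepsilon}$, hence to $\Omega_t$. By Lemma \ref{lem_equiv}, \eqref{eq_lower} and \eqref{eq_upper},
\[
\|y\|_A^2\le\|y\|^2_{\Omega_t}=\|y\|_\Omega^2\le|y'|^2_\Omega<\|y\|_A^2+\eta .
\]
This gives the equality of norms. If $y_\Omega$ is the harmonic representative of $y$, it also gives $|y'-y_\Omega|^2_\Omega=|y'|_\Omega^2-|y_\Omega|_\Omega^2<\eta$. As $y'$ vanishes on $\sT_\varepsilon$, the lemma follows.
\end{proof}

The metrics $\Omega_t$ are in general not quasi-isometric to $A$. So we still have to check that \eqref{eq_mu} remains true for them.

\begin{lemma}\label{lem_mu}
For $0<t<t_0$ we have $\mu=\kappa\,\omega_2^r\,\Omega_t^{-m}y$ in $H^{2d}(\Omega_t)$.
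\end{lemma}

\begin{proof}
The space $H^*(\Omega_t)$ does not depend on $t$, and both $A$ and $N=dd^c\varphi_1$ act on it. The form $d^c\varphi_1$ is bounded on the supports of $y$ and $\mu$, so $Ny=0$ and $N\mu=0$. Also $Ay=0$. By Lemmas \ref{lem_norm} and \ref{lem_convex}, the class $x=\Omega_t^{-m}y$ is independent of $t$, and $Nx=0$. So $e=\mu-\kappa\omega_2^rx$ satisfies $Ne=0$. We claim that
\begin{equation}\label{eq_limit}
\lim_{t\to0}\|e\|_{\Omega_t}=0 .
\end{equation}

Granting this, suppose that $e\ne0$, and let $j$ be maximal with $e'=A^je\ne0$. Then $e'$ is killed by every $\Omega_t$. Since $A\le2\Omega_t$, we have $\|e'\|_{\Omega_t}\to0$. But $\log\|e'\|_{\Omega_t}$ is convex by Lemma \ref{lem_convex}, and a convex function cannot tend to $-\infty$ at a finite endpoint. Hence $e=0$.

To prove \eqref{eq_limit}, write $\Omega_0=A$, and let $\Pi_t$ be the harmonic projection for $\Omega_t$, for $t\ge0$. Put $y_t=\Pi_ty$ and $e_t=\mu-\kappa\,\omega_2^r\wedge\Omega_t^{-m}y_t$, where the inverse is taken pointwise. Then $e_t$ represents $e$ for $t>0$, and $\Pi_0e_0=0$ by \eqref{eq_mu}.

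Given $\eta>0$, choose $y'=y+\nabla u$, with $u$ compactly supported, such that $|y'|_A^2<\|y\|_A^2+\eta^2$. Since $\|y\|_{\Omega_t}=\|y\|_A$, we have $|y'-y_t|_{\Omega_t}<\eta$ for all small $t\ge0$. So the fixed form $\alpha=\mu-\kappa\,\omega_2^r\wedge A^{-m}y'$ satisfies $|e_t-\alpha|_{\Omega_t}\le C\eta$ for all small $t\ge0$, with $C$ independent of $\eta$. It therefore suffices to show that
\[
\limsup_{t\to0}|\Pi_t\alpha|_{\Omega_t}\le|\Pi_0\alpha|_A .
\]
Pass to a sequence along which $|\Pi_t\alpha|_{\Omega_t}$ has a limit $c$, and along which $\Pi_t\alpha$ converges weakly on $p_2^{-1}(K)$ for each compact $K\subset U$. On these sets $\Omega_t\to A$ uniformly. So the limit $\alpha_0$ is closed and coclosed for $A$, with $|\alpha_0|_A\le c$. Since $\alpha$ is supported in one of these sets,
\[
c^2=\lim\,(\alpha,\Pi_t\alpha)_{\Omega_t}=(\alpha,\alpha_0)_A=(\Pi_0\alpha,\alpha_0)_A\le c\,|\Pi_0\alpha|_A .\qedhere
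\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_key}]
Fix $t\in(0,t_0)$. Given $\eta>0$, take $\varepsilon$ and $\Omega$ as in Lemma \ref{lem_norm}, and let $y_\Omega$ be the harmonic representative of $y$. By Lemma \ref{lem_mu}, the form $\kappa\,\omega_2^r\wedge\Omega^{-m}y_\Omega$ represents $\mu$ in $H^{2d}(\Omega)$. Pairing with the closed $L^2$-form $\tau_\varepsilon$ gives
\[
\Big|\int_{\tilde U}a\wedge b'\Big|=\kappa\,\Big|\int_{\sT_\varepsilon}\omega_2^r\wedge\Omega^{-m}y_\Omega\wedge\tau_\varepsilon\Big|\le C\sqrt\eta .
\]
By Lemma \ref{lem_tube}, the constant $C$ is independent of $\eta$ and $\varepsilon$. Now let $\eta\to0$.
\end{proof}

\section{Proof of the theorems}

\begin{proof}[Proof of Theorem \ref{thm_van}]
Suppose that $Z$ has dimension $d>0$ and that $\pi_1(Z_{\rm reg})$ has finite image $\Gamma_Z$. Let $\sP$ be the perverse intersection complex of $Z$. Then $H^{-d}(\sP)=\sN^{\Gamma_Z}$ has dimension $1/|\Gamma_Z|$. So largeness is necessary.

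Now let $\rho$ be large. We prove the vanishing by induction on the dimension $d$ of the support, the case $d=0$ being clear. By Lemma \ref{lem_infty}, we need not distinguish $H^*$ from $H^*_c$ modulo null modules. The induction hypothesis has two consequences for a constructible complex $\sF$ with support of dimension less than $d$.
\begin{enumerate}
\item[(i)] $H^j(\sF)$ is null if ${}^p\mathcal H^j(\sF)=0$.
\item[(ii)] Cup product with any class in $H^2(X,\C)$ has null image on $H^j(\sF)$.
\end{enumerate}
Indeed, (i) follows from the perverse truncation triangles. For (ii), the map $H^j({}^p\tau_{\le j}\sF)\to H^j(\sF)$ has null cokernel, and $H^{j+2}({}^p\tau_{\le j}\sF)$ is null.

We may assume that $\sP$ is simple. So it is the middle extension of $V[d]$, for an irreducible local system $V$ on some $U\subset Z$. Give $V$ the metric of Proposition \ref{prop_metric}. Suppose that the vanishing fails for $\sP$. By \eqref{eq_index}, there is a largest $r\ge1$ such that $b_r^{(2)}(\sP)$ or $b_r^{(2)}(\mathbb D\sP)$ is nonzero. We may assume that it is the first.

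The restriction of $\sP$ to $Z\setminus U$ lies in perverse degrees at most $-1$. By (i), the map $H_c^{d+i}(U,V\otimes\sN)\to H^i_c(\sP)$ is an almost isomorphism for $i\ge1$. The same holds for $V^*$ and $\mathbb D\sP$. So the groups $H^{d+r+2}_c(U,V\otimes\sN)$ and $H^{d+r+2}_c(U,V^*\otimes\sN)$ are null, and there is a class $b\in H_c^{d+r}(U,V\otimes\sN)$ which is not null.

Multiply $b$ by a projection close to $1$. By Lemma \ref{lem_HL}, we can arrange in this way that $\omega b=0$ and that the image of $b$ in $IH^{d+r}(V)$ is $\omega^ra$ for some $a$. This image is not null, by Theorem \ref{thm_moch}(3). Hence $b$ is nonzero in $H^{d+r}(\omega_P)$.

We claim that the restriction of $a$ to $H^{d-r}(U,V\otimes\sN)$ is not null. Suppose otherwise. Then, up to multiplication by projections increasing to $1$, the class $a$ comes from cohomology with supports in $D\cap M'$. This is the cohomology of a constructible complex on $X$ supported on $Z\setminus U$. Let $\omega_X$ be the pullback to $M$ of a K\"ahler form on $\Xb$. By (ii), $\omega_Xa=0$ in $H^*(\omega_P)$. So the complete K\"ahler form $\omega_\epsilon=\omega_X+\epsilon\omega_P$ satisfies $\omega_\epsilon^ra=\epsilon^rb$ and $\omega_\epsilon b=0$. By \eqref{eq_HR},
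\[
\|b\|^2_{\omega_\epsilon}=\epsilon^{-r}\|b\|^2_{\omega_P}\longrightarrow\infty\qquad\text{as }\epsilon\to0 .
\]
But $b$ is represented by a form supported over a compact subset of $U$, where $\omega_X$ is positive. So $\|b\|_{\omega_\epsilon}$ stays bounded. This proves the claim.

By duality, there is a class $b'\in H^{d+r}_c(U,V^*\otimes\sN)$ with $\int_{\tilde U}a\wedge b'\ne0$. Multiplying $b'$ by a projection close to $1$ preserves this property. As before, it lets us assume that $\omega b'=0$ and that the image of $b'$ is $\omega^ra'$ for some $a'$. This contradicts Proposition \ref{prop_key}, and the induction is complete. The formula for $\chi(X,\sP)$ follows from \eqref{eq_index}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main} and Corollary \ref{cor_main}]
A perverse sheaf over a field of characteristic zero is defined over a finitely generated subfield, which embeds in $\C$. So we may take complex coefficients. Theorem \ref{thm_van}, applied to the identity of $\pi_1(X)$, gives $\chi(X,\sP)=b_0^{(2)}(\sP)\ge0$. By Section \ref{sec_ex}, this applies to aspherical compact K\"ahler manifolds. The last assertion of the corollary is the case where $\sP$ is the intersection complex of $Z$.
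\end{proof}

\end{document}
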